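\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorem}{Theorem}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathcal V}

\begin{document}

\baselineskip=17pt

\title{Lagrange's four squares theorem with Chen primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In 1938 Hua \cite{Hua} showed that every large integer $N\equiv 5 \pmod{24}$ is a sum of five squares of primes. The solvability of
\begin{equation}\label{e1}
p_1^2+p_2^2+p_3^2+p_4^2=N
\end{equation}
for all large $N\equiv 4\pmod{24}$ was established only very recently, by Green and Peluse \cite{GP}. They report that a related proof was found by Ding, Li, Liu, Sun and Zhao; see also Sun \cite{Sun}.

\bigskip

A prime $p$ is called a Chen prime if $p+2$ has at most two prime factors, counted with multiplicity. Chen \cite{Chen} proved that there are infinitely many of them, and it is natural to ask which additive theorems remain true for these primes. For linear equations the answer is known. Matom\"aki and Shao \cite{MS} treated the ternary Goldbach problem, and Bienvenu, Shao and Ter\"av\"ainen \cite{BST} treated all systems of finite complexity. For squares the results are weaker. Tolev \cite{Tol} obtained Hua's theorem with primes for which the five numbers $p_i+2$ have at most $2,2,5,5,8$ prime factors, and the last three numbers were reduced by Cai and Lu \cite{CL}. As far as we know, it has not been proved that five squares of Chen primes suffice.

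\bigskip

For four squares there is a further difficulty. In \cite{GP} a weighted number of solutions of \eqref{e1} is bounded by the Gowers $U^3$-norm of any one of the weights, with a loss that exceeds every power of $\log N$. The primes are known to be uniform enough to absorb this loss, but the information about Chen primes in \cite{BST} is only qualitative. We show that, after some additional averaging, the $U^3$-norm can be replaced by the classical Weyl sums with phase $\alpha x^2+\beta x$. These can be estimated for Chen's sieve weights, and we arrive at the following result.

\begin{theorem}
For every sufficiently large $N\equiv 4\pmod{24}$ the equation \eqref{e1} has a solution in primes such that each of the numbers $p_1+2$, $p_2+2$, $p_3+2$, $p_4+2$ has at most two prime factors.
\end{theorem}

\bigskip

Since $5$ is a Chen prime, it follows that for each $s\ge4$ every large $N\equiv s\pmod{24}$ is a sum of $s$ squares of Chen primes. This includes the case $s=5$ studied in \cite{Tol} and \cite{CL}.

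The idea of averaging over many Gaussian integers with the same norm is taken from \cite{GP}. The main new point is assertion (III) below. Like \cite{GP}, we use the recent theorem that there are no Siegel zeros. It follows from the fact that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$ (see \cite{OAI}, and \cite{Ban} for an account of the later proof of GRH). We need it only for formula \eqref{e6}.

\bigskip

Throughout, $N\equiv4\pmod{24}$ is large, $X=\sqrt N$, $\LL=\log X$, $\ell=\log\LL$ and $I=(X/3,2X/3]$. The letter $p$ always stands for a prime and $1_{\mathbb P}$ is the indicator function of the primes. The functions $\tau,\varphi,\Lambda$ have their usual meaning, and $r_2(n)$ counts representations of $n$ by two squares. We write $m\equiv n\,(q)$ for a congruence, $n\sim U$ for $U<n\le2U$, $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t$ to $\ZZ$. We identify $\ZZ[i]$ with $\ZZ^2$. Finally, $\varepsilon>0$ is a small absolute constant.

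\bigskip

{\bf Proof of the Theorem:} Let $C$ be a large absolute constant and put
\begin{gather*}
A=20,\qquad B=10^4A,\qquad k_1=[B\ell],\qquad P_1=\LL^{B},\\
k_2=[\ell^C],\qquad P_2=\exp(\ell^C),\qquad Y=\exp(\ell^{3C}),\qquad z=\exp(\LL^{1/10}).
\end{gather*}
For $j=1,2$ fix $2k_j$ disjoint sets of primes $p\sim P_j$ with $p\equiv1\,(4)$ and $p\nmid N$, each set having at least $P_j^{0.99}$ elements. Draw one prime from every set, uniformly and independently. Let $D_j$ be the product of the first $k_j$ primes of size $P_j$, and let $D_j'$ be the product of the other $k_j$. Put $D=D_1D_2$ and $D'=D_1'D_2'$, so that $DD'\le Y$.

For each of these primes fix a factorization $p=\pi\bar\pi$ in $\ZZ[i]$ and choose one of the two factors at random. Multiplying the chosen factors gives Gaussian integers $\delta=\delta_1\delta_2$ and $\delta'$ with $|\delta_j|^2=D_j$ and $|\delta'|^2=D'$. We write $\EE$ for the expectation over all choices, and $\EE_\delta$ for the expectation over $\delta$ when $D$ is fixed. For functions supported on $[1,X]$ define
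\[
T(f_1,f_2,f_3,f_4)=\EE\,\frac{DD'}{X^2}
\sum_{\substack{x_1^2+x_2^2+x_3^2+x_4^2=N\\ \delta\mid x_1+ix_2,\ \ \delta'\mid x_3+ix_4}}
f_1(x_1)f_2(x_2)f_3(x_3)f_4(x_4).
\]

Let $\chi$ be the indicator function of the Chen primes in $I$. Let $\nu$ be that of the integers $x\in I$ for which $x(x+2)$ has no prime factor below $z$. We call a function $f$, supported on $[1,X]$, \emph{negligible} if
\begin{equation}\label{e2}
\sum_{x\in\mathcal P}|f(x)|^4\le|\mathcal P|
\end{equation}
for every arithmetic progression $\mathcal P$ with difference at most $Y$ and at least $X^{1/2}$ terms, and if
\begin{equation}\label{e3}
\sup_{\alpha,\beta}\Big|\sum_xf(x)e(\alpha x^2+\beta x)\Big|\le X\exp(-\LL^{1/20}).
\end{equation}
We shall prove three assertions.

\medskip
\noindent(I) \emph{We have $T(\nu,\nu,\nu,\nu)\gg\LL^{-1}$.}

\smallskip
\noindent(II) \emph{There are real functions $h\le\chi$ and $\kappa\ge\LL^{-2}$ on $I$ such that $\LL^{-5}(h-\kappa\nu)$ is negligible.}

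\smallskip
\noindent(III) \emph{If one of $f_1,\dots,f_4$ is negligible and the others are bounded by $1$, then $T(f_1,f_2,f_3,f_4)\ll\LL^{-A}$.}

\medskip
If $0\le f_2,f_3,f_4\le1$, then (II) and (III) give
\[
T(\chi,f_2,f_3,f_4)\ge T(h,f_2,f_3,f_4)\ge\LL^{-2}T(\nu,f_2,f_3,f_4)-O(\LL^{-15}),
\]
and the same holds in the other three positions. Hence, by (I),
\[
T(\chi,\chi,\chi,\chi)\ge\LL^{-8}T(\nu,\nu,\nu,\nu)-O(\LL^{-15})>0,
\]
which implies the Theorem.

\bigskip

\emph{We begin with} (I). Fix a smooth function $\psi$, supported in $(1/3,2/3)^4$, with $0\le\psi\le1$ and $\psi(\frac12,\frac12,\frac12,\frac12)=1$. For compact open $\mathcal Z\subset\ZZ_p^4$ let
\[
\mu_p(\mathcal Z)=\lim_{n\to\infty}p^n\operatorname{meas}\{\mathbf x\in\mathcal Z:\ |\mathbf x|^2\equiv N\,(p^n)\}.
\]
We use Kloosterman's asymptotic formula with a congruence condition (see \cite{Mal}, \cite{HB}, and compare \cite[Proposition 1.5]{GP}). It states that, uniformly in $q$ and $\mathbf a$,
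\begin{equation}\label{e4}
\sum_{\substack{|\mathbf x|^2=N\\ \mathbf x\equiv\mathbf a\,(q)}}\psi(\mathbf x/X)
=c_\psi X^2\prod_p\mu_p(\mathbf a+q\ZZ_p^4)+O\big(q^{O(1)}X^{7/4}\big),\qquad c_\psi>0 .
\end{equation}
Let us recall why the dependence on $q$ is polynomial. The method of \cite{HB} expresses the left side, up to a factor $1+O(X^{-10})$, as
\[
X^{-2}\sum_{k\ll X}\sum_{\mathbf c\in\ZZ^4}(kq)^{-4}S_k(\mathbf c)I_k(\mathbf c/q).
\]
Write $k=k'k''$ with $k'\mid(2q)^\infty$ and $(k'',2q)=1$. Gauss sums and Weil's bound show that the complete sum $S_k(\mathbf c)$ is $\ll q^{O(1)}k'^3k''^{5/2+\varepsilon}(k'',N)^{1/2}$. For $\mathbf c\ne\mathbf 0$ the integral $I_k(\mathbf c/q)$ is $\ll qkX^{3+\varepsilon}$, and it decays rapidly once $|\mathbf c|>qX^\varepsilon$. So these terms contribute $\ll q^{O(1)}X^{3/2+O(\varepsilon)}$, while $\mathbf c=\mathbf 0$ gives the main term.

Fix $\delta,\delta'$. Among the solutions with $\delta\mid x_1+ix_2$ and $\delta'\mid x_3+ix_4$, weighted by $\psi$, we sift $\prod x_j(x_j+2)$ by the primes below $z$. By \eqref{e4} this problem has a multiplicative density function $\omega(p)$ and level of distribution $X^c$ for some absolute $c>0$.

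For odd $p$ each nonzero solution modulo $p$ has $\mu_p$-measure $p^{-3}$, and the zero class has measure $O(p^{-2})$. If $p\nmid2DD'$, the total measure is at least $1-p^{-2}$, and $p^2+O(p)$ solutions have a prescribed coordinate. Thus $\omega(p)\le8/p+O(p^{-2})$. If $p\mid DD'$, then $p(p-1)$ solutions satisfy the divisibility condition, and $\omega(p)\ll1/p$. Note that $\sum_{p\mid DD'}1/p=o(1)$.

We also have $1-\omega(p)\gg1$ for the small primes. For $p=2$ take all $x_j$ odd, and for $p=3$ take all $x_j\equiv2\,(3)$. For $p\ge5$ every residue is a sum of four nonzero squares, by the Cauchy--Davenport theorem, and every nonzero square has a root different from $-2$. The fundamental lemma of the sieve now gives the lower bound $\gg X^2(DD')^{-1}(\log z)^{-8}$, and (I) follows.

\bigskip

\emph{We turn to} (II). Put $z_1=X^{1/8}$, $z_2=X^{1/3-5\varepsilon}$ and $\Delta=X^{1/2-4\varepsilon}$. We use Rosser's weights for the linear sieve (see \cite[Chapter 12]{FI}). Let $\lambda^-$ be the lower weights of level $\Delta$ and $\lambda_p^+$ the upper weights of level $\Delta/p$, both for the primes in $[z,z_1)$. Let $\lambda^+$ be the upper weights of level $\Delta$ for the primes in $[z,X^{1/4})$. Let $\varrho(n)$ count the representations $n=p_1p_2p_3$ with $p_1\ge z_1$ and $z_2\le p_2\le p_3$. Following Chen, set
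\begin{align*}
h_0(x)={}&1_{\mathbb P}(x)\Big(\sum_{d\mid x+2}\lambda^-(d)-\frac12\sum_{z_1\le p<z_2}\ \sum_{pd\mid x+2}\lambda_p^+(d)\Big)\\
&-\frac12\varrho(x+2)\sum_{d\mid x}\lambda^+(d).
\end{align*}
Let $h=\nu\,(h_0-h_1)$, where $h_1$ is the indicator function of the $O(X^{7/8})$ integers $x\in I$ with $p^2\mid x+2$ for some $p\ge z_1$.

Clearly $h_0\le1$. If $h(x)>0$, then $x$ is prime and $x+2$ is squarefree with no prime factor below $z_1$. Moreover $j+\varrho(x+2)\le1$, where $j$ is the number of prime factors of $x+2$ below $z_2$. Suppose that $x+2$ had three or more prime factors. Since $z_1z_2^3>X$, it would have exactly three, and then either $j=1$ and $\varrho(x+2)=1$, or $j=0$ and $\varrho(x+2)=3$. Both cases are excluded, so $h\le\chi$.

Let $S^-,S_p^+,S^+$ be the sums $\sum_d\lambda(d)/\varphi(d)$ formed with the three systems of weights. Define
\begin{gather*}
\varrho^*(t)=\sum_{\substack{p_1\ge z_1,\ p_2\ge z_2\\ p_1p_2^2\le t}}\frac1{p_1p_2\log(t/p_1p_2)},\\
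\kappa(t)=\prod_{p<z}\Big(1-\frac1p\Big)^{-1}
\Big\{\frac1{\log t}\Big(S^--\frac12\sum_{z_1\le p<z_2}\frac{S_p^+}{p-1}\Big)-\frac12S^+\varrho^*(t+2)\Big\}.
\end{gather*}
On $I$ the size and the total variation of $\kappa$ are $O(\LL^2)$, and
\[
\LL\,\varrho^*(t+2)=c_0+O(\varepsilon),\qquad c_0=\int_{1/8}^{1/3}\frac{\log(2-3u)}{u(1-u)}\,du=0.363\dots
\]
The functions of the linear sieve are $2e^{\gamma_0}s^{-1}$ for $1\le s\le3$ and $2e^{\gamma_0}s^{-1}\log(s-1)$ for $2\le s\le4$, where $\gamma_0$ is Euler's constant. So the expression in braces is at least $8e^{\gamma_0}\LL^{-2}\log z$ times
\[
\frac{\log3}2-\int_{1/8}^{1/3}\frac{du}{u(4-8u)}-\frac{c_0}4-O(\varepsilon)
=\frac14\Big(\log\frac32-c_0\Big)-O(\varepsilon)>0 .
\]
Hence $\kappa\ge\LL^{-2}$. Also $|h(x)|\ll\nu(x)(\tau(x)+\tau(x+2))$ and $Y<z$. Therefore Shiu's upper bound \cite{Shiu} for $\tau^4$ in reduced residue classes shows that $\LL^{-5}(h-\kappa\nu)$ satisfies \eqref{e2}.

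\bigskip

To verify \eqref{e3} we first show that
\begin{equation}\label{e5}
\sum_{x\in J,\ x\equiv a\,(q)}\big(h(x)-\kappa(x)\nu(x)\big)\ll X/z
\end{equation}
for all $q<z$, all $a$ and all intervals $J\subset I$. We may assume that $(a(a+2),q)=1$. As there are no Siegel zeros, the Bombieri--Vinogradov theorem and its bilinear version (see \cite[Chapter 9]{FI}) hold in the form
\begin{equation}\label{e6}
\sum_{d\le X^{1/2-\varepsilon}}\max_{(a,d)=1}\ \max_{J\subset[X/4,X]}
\Big|\sum_{\substack{n\in J\\ n\equiv a\,(d)}}g(n)-\frac1{\varphi(d)}\int_Jg^*(t)\,dt\Big|\ll Xe^{-\LL^{1/3}}
\end{equation}
for $(g,g^*)=(1_{\mathbb P},1/\log)$ and $(g,g^*)=(\varrho,\varrho^*)$. In each term of $h_0$ we detect the factor $\nu$ by the fundamental lemma with level $X^\varepsilon$, and we apply \eqref{e6}. For $\kappa\nu$ we use the fundamental lemma and partial summation. In both cases the sum equals
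\[
\frac1{\varphi(q)}\prod_{\substack{2<p<z\\ p\nmid q}}\frac{p-2}{p-1}\ \prod_{p<z}\Big(1-\frac1p\Big)\int_J\kappa(t)\,dt+O(X/z),
\]
and \eqref{e5} follows.

\bigskip

Until the end of the proof of (II) we write $U\lessapprox V$ for $U\le V\exp(O(\LL^{1/20}))$. Let $P$ be a real polynomial of degree at most $k$, where $k\in\{1,2\}$, and let $\alpha$ be its coefficient of $x^k$. We claim that for every interval $J$
\begin{equation}\label{e7}
\Big|\sum_{x\in J}(h-\kappa\nu)(x)e(P(x))\Big|\gtrapprox X
\quad\Longrightarrow\quad\|q\alpha\|\lessapprox X^{-k}\ \text{ for some }1\le q\lessapprox1 .
\end{equation}
This implies \eqref{e3}. Indeed, suppose that \eqref{e3} fails at $\alpha,\beta$, and apply \eqref{e7} with $k=2$. Partial summation and an expansion in additive characters modulo $q$ remove the factor $e(\alpha x^2)$. We then apply \eqref{e7} with $k=1$, and another partial summation contradicts \eqref{e5}.

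The proof of \eqref{e7} follows the method used for linear phases in \cite{Mik}, \cite{Mat} and \cite{MS}. We need two standard facts (see \cite[Section 2]{MSTT}). The first is Weyl's inequality: if a sum of $e(P(n))$ over $\lessapprox H$ consecutive integers is $\gtrapprox H$, then $\|q\alpha\|\lessapprox H^{-k}$ with $1\le q\lessapprox1$. The second is Vinogradov's lemma: if $j$ is fixed and $\|\theta n^j\|\le\eta\le X^{-\varepsilon/2}$ for $\gtrapprox H$ integers $0<|n|\le H$, then $\|q\theta\|\lessapprox\eta H^{-j}$ with $1\le q\lessapprox1$. The lemma extends to monomials in several variables. One treats the variables in turn, fixing $q$ at each step by the pigeonhole principle.

Replace the conditions in $\nu$ that are not automatic by fundamental lemma weights of level $X^\varepsilon$. By Cauchy's inequality this costs $O(X\exp(-\LL^{1/2}))$. Then apply partial summation, and decompose $\Lambda$ by Vaughan's identity with both parameters equal to $X^{1/3}$. In the term containing $\varrho$ take $x+2$ as the variable, which does not change $\alpha$. We obtain a sum of absolute value $\gtrapprox X$ of the shape
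\begin{equation}\label{e8}
\sum_{\substack{d\le X^{1/2-3\varepsilon}\\ 2\nmid d}}c(d)\sum_{\substack{mn\in J'\\ mn\equiv a\,(d)}}u_mv_n\,e(P(mn)),
\end{equation}
where $a=\pm2$, $c(d)\ll1$, $J'\subset[X/4,X]$ is an interval, and $u_m,v_n$ are divisor-bounded. By the moments of $\tau$ we may discard large coefficients and assume $|u_m|,|v_n|\lessapprox1$. There are two cases.

In the first case $v_n=1$ and $m\le X^{1/3}$. This includes the contribution of $\kappa\nu$. For some $U,R$ there are $\gtrapprox UR$ pairs $m\sim U$, $d\sim R$ for which the sum over $n$ is $\gtrapprox X/UR$. For them Weyl's inequality gives $\|q\alpha m^kd^k\|\lessapprox(UR/X)^k$, and Vinogradov's lemma yields \eqref{e7}.

In the second case $n\sim U\le X^{1/2}$. Here $U\gg X^{1/3}$ for the terms arising from $\Lambda$, and $U\gg z_1$ for the term containing $\varrho$, in which $n=p_1$. Every $d$ that occurs can be written as
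\begin{equation}\label{e9}
d=d_1d_2,\qquad d_1\le UX^{-4\varepsilon},\qquad d_2\le X^{1/2+\varepsilon}/U .
\end{equation}
To see this, recall that our Rosser weights of level $\Delta'$ are supported on products of decreasing primes with $p_1\cdots p_{j-1}p_j^2\le\Delta'$ for all $j$. So, whenever $\Delta'=\Delta_1\Delta_2$ with $\Delta_i\ge1$, the primes can be distributed one at a time between two factors bounded by $\Delta_1$ and $\Delta_2$. The prime $p<z_2$, if present, goes into $d_1$, and the divisor from the fundamental lemma goes into $d_2$.

Fix one factorization \eqref{e9} for each $d$ and restrict to $d_1\sim R_1$, $d_2\sim R_2$. Put $H=X/(UR_1R_2^2)\ge X^{2\varepsilon}$. Cauchy's inequality in $m$ and $d_1$, applied to \eqref{e8}, gives
\[
\sum_{d_1,d_2,d_2'}\ \sum_{n\equiv n'\ (d_1(d_2,d_2'))}\Big|\sum_me\big(P(mn')-P(mn)\big)\Big|\gtrapprox\frac{XU}{R_1}\ge X^{1+4\varepsilon}.
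\]
Here $m$ runs over $O(H\,(d_2,d_2'))$ consecutive terms of a progression with difference $d_1[d_2,d_2']$. The terms with $n=n'$ contribute $O(X\LL)$. Those with $n\ne n'$ and $(d_2,d_2')>G$ contribute $O(XU/R_1G)$. So we may assume that $(d_2,d_2')\lessapprox1$ and that $n'=n+jd_1$ with $0<|j|\le U/R_1$. Put $s=n+n'$. There are $O(R_2^2U^2)$ tuples $(d_1,d_2,d_2',j,s)$, and for $\gtrapprox R_2^2U^2$ of them the inner sum is $\gtrapprox H$. For these, Weyl's inequality gives
\[
\big\|q\alpha\,j\,s^{k-1}d_1^{k+1}(d_2d_2')^k\big\|\lessapprox H^{-k}.
\]
The monomial has size $(UR_1R_2^2)^k=(X/H)^k$, so Vinogradov's lemma yields \eqref{e7}. This proves (II).

\bigskip

\emph{It remains to prove} (III). The map $x+iy\mapsto y+ix$ only replaces $\delta$ by $\bar\delta$, and the two pairs of variables play the same role. So we may assume that $f_1=f$ is negligible. For $g$ supported on $[1,X]$ with $|g|\ll1$, put
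\begin{gather*}
\mathcal A_g(w)=\EE_\delta\,f(\operatorname{Re}\delta w)\,g(\operatorname{Im}\delta w),\qquad w\in\ZZ[i],\\
\VV(f,g)=\EE\,\frac D{X^2}\sum_w|\mathcal A_g(w)|^2,\qquad
\VV'(f,g)=\EE\,\frac{DD'}{X^2}\sum_{D|w|^2\equiv N\,(D')}|\mathcal A_g(w)|^2 .
\end{gather*}
The square roots of $\VV$ and $\VV'$ are seminorms in $f$. As in \cite{GP}, Cauchy's inequality and Shiu's bound give
\begin{equation}\label{e10}
|T|^2\le\VV'(f,f_2)\ \EE\,\frac{DD'}{X^2}\sum_{\substack{Dn+D'n'=N\\ n,n'\ge1}}r_2(n)r_2(n')^2\ll\LL^{10}\,\VV'(f,f_2).
\end{equation}

Let $\tilde\delta$ be a second, independent choice of $\delta$ with the same $D$. Write $\delta w=x+iy$ and $\tilde\delta w=\tilde x+i\tilde y$. Then
\[
\VV(f,g)=\EE\,\Sigma(\delta,\tilde\delta),\qquad
\Sigma(\delta,\tilde\delta)=\frac D{X^2}\sum_wf(x)g(y)\overline{f(\tilde x)g(\tilde y)} .
\]
Put $\tilde\delta\bar\delta=b+ic$. This number is a positive integer times the square of the product of those factors of $\tilde\delta$ that do not divide $\delta$. Hence $b\ne0$ always, and $p\nmid bc$ if $\delta$ and $\tilde\delta$ differ at $p$. Adding $i\bar\delta$, $\bar\delta$, $i\overline{\tilde\delta}$ or $\overline{\tilde\delta}$ to $w$ changes $(x,y,\tilde x,\tilde y)$ by
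\begin{equation}\label{e11}
(0,D,-c,b),\qquad(D,0,b,c),\qquad(c,b,0,D),\qquad(b,-c,D,0)
\end{equation}
respectively. These four Gaussian integers are primitive vectors, so they generate the kernels of the forms $x,y,\tilde x,\tilde y$. In particular, Cauchy's inequality and \eqref{e2} give $\Sigma(\delta,\tilde\delta)\ll1$.

Write $f=f^\flat+f^\sharp$, where $f^\flat$ retains the values of $f$ with absolute value at most $\LL^{10A}$. The conditions $\delta\mid x+iy$ and $x^2+y^2\equiv N\,(D')$ define at most $DD'$ classes modulo $DD'$. Applying \eqref{e2} in each class, we get
\begin{equation}\label{e12}
\VV(f^\sharp,g),\ \VV'(f^\sharp,g)\ll\LL^{-20A}.
\end{equation}

\bigskip

Next we show that congruence conditions to our random moduli can be removed. Let $\Phi(w)=\prod_{j=1}^4\phi_j(l_j(w))$, where $|\phi_j|\le1$ and the $l_j$ are nonzero integral linear forms on $\ZZ^2$ with coefficients at most $Y$. Let $v_j$ generate the kernel of $l_j$. Suppose that $\Phi(w)=0$ for $|w|>R$, where $R\ge X/Y$. Let $p_1,\dots,p_m$ be some of the random primes and let $Z_n\subset(\ZZ/p_n\ZZ)^2$, the pairs $(p_n,Z_n)$ being independent. Assume that $Z_n$ has $p_n$ or $p_n-1$ elements, at most two of which lie on any line parallel to one of the $v_j$. We claim that
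\begin{equation}\label{e13}
\EE\sum_w\Phi(w)\prod_{n\le m}p_n1_{Z_n}(w)=\sum_w\Phi(w)+O\big(R^2\LL^{-100A}\big).
\end{equation}

We remove the factors one at a time, splitting $w$ into classes modulo the product $q\le Y$ of the remaining primes. Let $(p,Z)$ be the pair being removed, with $p\sim P$. Put $\Omega_Z=p1_Z-|Z|/p$ and $\Omega=\EE\,\Omega_Z$. It suffices to show that
\[
\sum_{w\equiv w_0\,(q)}\Omega(w)\Phi(w)\ll R^2q^{-2}P^{-1/20}.
\]
Replace $w$ by $w+q\sum_jh_jv_j$ and average over $1\le h_j\le(2P)^{16}$. The $j$-th factor of $\Phi$ does not depend on $h_j$. So four applications of Cauchy's inequality bound our sum by $O(R^2q^{-2}\Theta^{1/16})$, where $\Theta$ is the mean value of
\[
\prod_{\epsilon\in\{0,1\}^4}\Omega_{Z_\epsilon}\Big(w+q\sum_jh_j^{(\epsilon_j)}v_j\Big).
\]
The mean is taken over $w\equiv w_0\,(q)$ in a square of side $6R$, over the eight shifts, and over sixteen independent copies $(p_\epsilon,Z_\epsilon)$ of $(p,Z)$. With an error $O(X^{-1/2})$ we may let $w$ run over a complete system of residues modulo $\prod p_\epsilon$. The mean over $w$ then vanishes if some prime occurs exactly once.

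Suppose instead that $n$ distinct primes occur, each at least twice. Up to a bounded factor, the shifts are also uniformly distributed modulo these primes. Two given vertices with the same prime $p$ both lie in their sets with probability at most $2p^{-2}$. Indeed, the first does so with probability at most $1/p$, and the second contains a shift that does not occur in the first. Thus a prime occurring $t$ times contributes $O(P^{t-2})$, and the mean is $O(P^{16-2n})$. Such a pattern of primes has probability $O(P^{-0.99(16-n)})$. Hence $\Theta\ll P^{-0.85}$, and \eqref{e13} follows.

\bigskip

We apply \eqref{e13} twice, with $\Phi$ a multiple of $f^\flat(x)g(y)\overline{f^\flat(\tilde x)g(\tilde y)}$. First take the primes dividing $D'$, and let $Z$ be the nonsingular conic $D|w|^2\equiv N\,(p)$. Together with \eqref{e12} this gives $\VV'(f,g)\ll\VV(f,g)+\LL^{-20A}$. By \eqref{e10} it is therefore enough to prove that
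\begin{equation}\label{e14}
\VV(f,f_2)\le\LL^{-4A}.
\end{equation}

For the second application, use Cauchy's inequality to move the average over $\delta_2$ outside the square in $\VV(f^\flat,g)$, and take $\delta_2w$ as the new variable. Apply \eqref{e13} with the primes dividing $D_2$, letting $Z$ be the set of multiples of the chosen factor of $p$. What remains is the expression $\VV(f^\flat,g)$ formed with $D_1$ in place of $D$.

Put $E=\exp(\ell^3)$, so that $D_1\le E$, and fix a prime $M\sim10EX$. The pairs $\delta_1=\tilde\delta_1$ have probability $2^{-k_1}$. For the other pairs the four linear forms are pairwise independent modulo $M$. Restrict $w$ to $[-2X,2X]^2$ and expand this cutoff in characters modulo $M$, at a cost $O(\LL^2)$. The characters can be absorbed in $f^\flat(x)$ and $f^\flat(\tilde x)$. The generalized von Neumann theorem, applied as in \cite[Section 2]{GP}, now gives
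\begin{equation}\label{e15}
\VV(f,g)\ll\LL^{-20A}+E^4\|g\|_{U^3(\ZZ/M\ZZ)} .
\end{equation}
It is essential that the loss $E^4$ does not depend on $C$.

\bigskip

Assume that \eqref{e14} is false. From now on $K$ denotes quantities of size at most $\exp(\ell^{O(1)})$, not always the same, with an absolute implied constant that is independent of $C$. We choose $C$ so large that $2^{k_2}$ and $P_2^{1/10}$ exceed every $K$ that occurs. We use $K'$ in the same way, but allow its implied constant to depend on $C$.

We first replace $f_2$ by a structured function. For this we pass to a dual function, a device familiar from \cite{PP}. For $1\le y_0\le X$ let
\[
g^*(y_0)=\EE\,\frac DX\sum_{w:\ y=y_0}\overline{f(x)}\,f(\tilde x)f_2(\tilde y).
\]
By \eqref{e11} and \eqref{e2} we have $|g^*|\ll1$. For every $g$ supported on $[1,X]$,
\begin{equation}\label{e16}
\frac1X\sum_yg(y)\overline{g^*(y)}=\EE\,\frac D{X^2}\sum_w\mathcal A_g(w)\overline{\mathcal A_{f_2}(w)}\ll\VV(f,g)^{1/2}.
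\end{equation}
The identity with $g=f_2$ shows that $\sum|g^*|^2\ge X\LL^{-8A}$. The inequality with $g=g^*$ then gives $\VV(f,g^*)\gg\LL^{-16A}$. By \eqref{e15} we obtain $\|g^*\|_{U^3(\ZZ/M\ZZ)}\ge E^{-5}$.

We use the inverse theorem of Green and Tao \cite{GT} with the bounds of Sanders \cite{San} (see also \cite[Appendix A]{Leng}). It states that a $1$-bounded function on $\ZZ/M\ZZ$ with $U^3$-norm at least $\sigma$, where $\sigma$ is small, correlates with a locally quadratic phase on a translate of a regular Bohr set. The rank is at most $(\log1/\sigma)^{O(1)}$, and the radius and the correlation are at least $\exp(-(\log1/\sigma)^{O(1)})$.

Add the frequency $1/M$ and shrink the radius by a large factor $K$. The new Bohr set contains a proper symmetric progression of size at least $M/K$ (see \cite[Proposition 4.23]{TV}). By regularity we may average the correlation over translates of the nonnegative part of this progression. We discard the few translates that leave the original Bohr set or straddle an endpoint of $[1,X]$. On each remaining translate the phase is a quadratic polynomial in the coordinates.

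In this way we find $r\le\ell^{O(1)}$, integers $L_i\ge2$, a box $\mathcal B=\{v\in\ZZ^r:\ 0\le v_i<L_i\}$, and an integral linear form $\gamma(v)=\sum v_i\gamma_i$ that is injective on $\{|v_i|<L_i\}$. We also find a function $F$, supported on a set $y_1+\gamma(\mathcal B)\subset[1,X]$, such that
\[
F(y_1+\gamma(v))=e(\phi(v)),\qquad\Big|\sum_yF(y)\overline{g^*(y)}\Big|\ge X/K .
\]
Here $\phi$ is a quadratic polynomial with coefficients in $[0,1)$. In particular $|\mathcal B|\ge X/K$, and \eqref{e16} gives
\begin{equation}\label{e17}
\VV(f,F)\ge1/K .
\end{equation}

\bigskip

We need to describe the Fourier coefficients modulo $M$ of $F_h(y)=F(y+h)\overline{F(y)}$. This function vanishes unless $h=\gamma(u)$ with $|u_i|<L_i$. In that case, up to a constant factor, it equals $e(\sum\mu_i(u)v_i)$ on a sub-box of $\mathcal B$, where the $\mu_i$ are real linear forms. Hence
\begin{equation}\label{e18}
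|\widehat{F_h}(j)|=\Big|\frac1M\sum_yF_h(y)e(-jy/M)\Big|\le\frac1M\prod_{i\le r}\min\Big(L_i,\ \frac1{\|\mu_i(u)-j\gamma_i/M\|}\Big).
\end{equation}
Let $\mathcal J$ be the set of $j$ modulo $M$ with $\|j\gamma_i/M\|\le1/(10rL_i)$ for all $i$. Parseval's identity for the set $\gamma(\mathcal B)$ gives $|\mathcal J|\le4M/|\mathcal B|\le K$. A box in $(\mathbb R/\ZZ)^r$ with sides $1/(10rL_i)$ contains the point $(j\gamma_i/M)_i$ for at most $|\mathcal J|$ values of $j$. Summing \eqref{e18} over such boxes, we find
\begin{equation}\label{e19}
\sum_{j\bmod M}|\widehat{F_h}(j)|\le O(r\LL)^r\le K .
\end{equation}

Let $\eta=1/K$, with $K$ to be fixed below. For $\mathbf e=(u,j,m)\in\mathbb R^r\times\mathbb R\times\mathbb R^r$ define $\gamma(\mathbf e)=\gamma(u)$, $\xi(\mathbf e)=j/M$ and the norm
\[
|\mathbf e|_*=\max_i\ \max\Big(\frac{|u_i|}{L_i},\ \frac{|j|}M,\ \eta L_i\Big|\mu_i(u)-\frac{j\gamma_i}M-m_i\Big|\Big).
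\]
Then $|\gamma(\mathbf e)|\le2X|\mathbf e|_*$. By \eqref{e18}, if $0\le j<M$ and $|\widehat{F_h}(j)|\ge\eta$, there is an integer vector $\mathbf e$ with
\begin{equation}\label{e20}
|\mathbf e|_*\le1,\qquad\gamma(\mathbf e)=h,\qquad\xi(\mathbf e)=j/M .
\end{equation}
Moreover, for every $h$ and every $R\ge1$,
\begin{equation}\label{e21}
\#\{\mathbf e\in\ZZ^{2r+1}:\ |\mathbf e|_*\le R,\ \gamma(\mathbf e)=h\}\le KR^{2r+1}.
\end{equation}
To see this, cut the ball into $KR^{2r+1}$ cells in which $u_i$, $j$ and $\mu_i(u)-j\gamma_i/M-m_i$ vary by less than $L_i$, $M/2$ and $1/(10rL_i)$ respectively. Two of the counted points in one cell differ by a vector $(0,j,m)$ in which $j\in\mathcal J$ and $m$ is determined by $j$.

\bigskip

We return to \eqref{e17}, forming $\Sigma(\delta,\tilde\delta)$ with $g=F$. Call a pair $(\delta,\tilde\delta)$ \emph{good} if $|\Sigma(\delta,\tilde\delta)|\ge1/K$ and its members differ at some prime $p\mid D_2$. They agree at all these primes with probability $2^{-k_2}$, so good pairs have probability at least $1/K$. Attach one such prime $p$ to each good pair. A given prime divides $D_2$ with probability at most $P_2^{-0.99}$, so at least $P_2^{1/2}$ different primes are attached to good pairs.

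Consider a good pair. Apply Cauchy's inequality in $x$ and use the first vector in \eqref{e11}. With $f_h$ defined like $F_h$, we get
\[
\sum_{|s|\le X/D}|\Sigma_s|\ge\frac{X^3}{KD^2},\qquad
\Sigma_s=\sum_{w:\ 1\le\tilde x,\tilde y\le X}F_{Ds}(y)\,\overline{F_{bs}(\tilde y)\,f_{-cs}(\tilde x)} .
\]
Since $\Sigma_s\ll X^2/D$, there are at least $X/(KD)$ integers $s$ with $|\Sigma_s|\ge X^2/(KD)$. We call these $s$ good as well.

For a good $s$, expand $F_{Ds}$ and $F_{bs}$ in Fourier series and omit the coefficients smaller than $\eta$. By \eqref{e19} each omitted part has mean square at most $K\eta$ on $\ZZ/M\ZZ$, and each retained part is bounded by $K$. Every value of $y$, $\tilde x$ or $\tilde y$ is taken $O(X/D)$ times, and $\sum|f_{-cs}|^2\le X$. So $\Sigma_s$ changes by at most $K\eta^{1/2}X^2/D$, with $K$ independent of $\eta$. We fix $\eta$ so that this is less than $|\Sigma_s|/2$. By \eqref{e19} there are retained frequencies $j,\tilde j$ such that
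\begin{equation}\label{e22}
\Big|\sum_{w:\ 1\le\tilde x,\tilde y\le X}\overline{f_{-cs}(\tilde x)}\,e\Big(\frac{jy-\tilde j\tilde y}M\Big)\Big|\ge\frac{X^2}{KD}.
\end{equation}
Let $\mathbf e(s)$ and $\tilde{\mathbf e}(s)$ be the corresponding vectors \eqref{e20}, so that $\gamma(\mathbf e(s))=Ds$ and $\gamma(\tilde{\mathbf e}(s))=bs$.

We draw two conclusions from \eqref{e22}. First, for fixed $\tilde x$ the sum is a geometric progression with ratio $e((bj-D\tilde j)/M)$, by \eqref{e11}. Therefore $\mathbf k=b\,\mathbf e(s)-D\,\tilde{\mathbf e}(s)$ satisfies
\begin{equation}\label{e23}
\gamma(\mathbf k)=0,\qquad|\mathbf k|_*\le2Y,\qquad\|\xi(\mathbf k)\|\le KY/X .
\end{equation}
Second, for fixed $\tilde y$ the variable $\tilde x$ runs over a class modulo $D$, and $y=(b\tilde y-c\tilde x)/D$. Detecting the class by additive characters, we find a real $\beta_s$ with
\begin{equation}\label{e24}
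\Big|\sum_xf_{-cs}(x)e(\beta_sx)\Big|\ge\frac X{KD},\qquad D\beta_s\equiv c\,\xi(\mathbf e(s))\pmod1 .
\end{equation}

\bigskip

Our aim is now to show that $\xi(\mathbf e(s))$ is essentially a linear function of $s$. Let $\mathcal U$ be the real span of the vectors $\mathbf k$ arising from all good pairs and all good $s$. Choose a basis $\mathbf k_1,\dots,\mathbf k_n$ of $\mathcal U$ among these vectors. Call an integer vector $\mathbf a$ \emph{short} if $|\mathbf a|_*\le Y^{-3}$. We claim that
\begin{equation}\label{e25}
\mathbf n:=\gamma(\mathbf a_2)\,\mathbf a_1-\gamma(\mathbf a_1)\,\mathbf a_2\in\mathcal U\qquad\text{for all short }\mathbf a_1,\mathbf a_2 .
\end{equation}

Suppose not. A suitable minor of the matrix $(\mathbf k_1,\dots,\mathbf k_n,\mathbf x)$ is then an integral linear form $l(\mathbf x)$ that vanishes on $\mathcal U$ and satisfies $0<|l(\mathbf n)|\le X^{O(r)}$. The integer $l(\mathbf n)$ has $O(r\LL)$ prime factors. So there is a good pair whose attached prime $p$ does not divide $l(\mathbf n)$. For this pair and every good $s$ we have $b\,l(\mathbf e(s))=D\,l(\tilde{\mathbf e}(s))$. Since $p\mid D$ and $p\nmid b$, it follows that
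\[
p\mid l(\mathbf e(s)).
\]
Let $\mathbf n'$ be obtained from $\mathbf n$ by replacing the coefficients $\gamma(\mathbf a_1)$, $\gamma(\mathbf a_2)$ with their least nonnegative residues modulo $D$. Then $|\mathbf n'|_*\le2Y^{-2}$, $D\mid\gamma(\mathbf n')$ and $p\nmid l(\mathbf n')$. Consider the vectors
\[
\mathbf e(s)+t\,\mathbf n',\qquad s\text{ good},\quad0\le t<p .
\]
They are distinct, because the value of $l$ modulo $p$ determines $t$, and then the value of $\gamma$ determines $s$. They have norm at most $2$, and $D$ divides their values of $\gamma$. By \eqref{e21} there are at most $KX/D$ such vectors. Hence $pX/(KD)\le KX/D$, which is impossible since $p>P_2$. This proves \eqref{e25}.

\bigskip

The form $\gamma$ vanishes on $\mathcal U$. By \eqref{e21}, the ball of radius $2Y$ in $\mathcal U$ therefore contains at most $K'$ integer points. Normalize the measure on $\mathcal U$ so that $\mathcal U\cap\ZZ^{2r+1}$ has covolume $1$. By van der Corput's form of Minkowski's theorem the ball has volume at most $2^nK'$. So any $n$ real vectors in it have determinant at most $n!\,K'$ in absolute value. It follows that $\mathbf k_1,\dots,\mathbf k_n$ generate a sublattice of index $Q\le K'$ in $\mathcal U\cap\ZZ^{2r+1}$. By Cramer's rule, every vector of $\mathcal U$ with norm at most $1$ has coordinates at most $K'$ in this basis. (If $n=0$, take $Q=1$.)

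Define a linear form $\rho$ on $\mathcal U$ by the conditions $\rho(\mathbf k_i)\equiv\xi(\mathbf k_i)\pmod1$ and $|\rho(\mathbf k_i)|=\|\xi(\mathbf k_i)\|$. By \eqref{e23} we have $|\rho(\mathbf x)|\le K'|\mathbf x|_*/X$. By the Hahn--Banach theorem $\rho$ extends to $\mathbb R^{2r+1}$ with the same bound. The form $Q(\xi-\rho)$ takes integer values on $\mathcal U\cap\ZZ^{2r+1}$.

Fix one good pair, and cover the unit ball by $K'$ sets of diameter $Y^{-3}$. One of them contains $\mathbf e(s)$ for all $s$ in a set $\mathcal S$ of at least $X/K'$ good integers. The differences of these vectors are short, so $\gamma$ does not vanish on the group $\Gamma$ generated by the short vectors. By \eqref{e25} and linearity, $\Gamma\cap\ker\gamma\subset\mathcal U$. Thus on $\Gamma$ the value of $Q(\xi-\rho)$ modulo $1$ depends only on $\gamma$, and so it equals $\theta\gamma$ for some real $\theta$. Consequently there is a real $\theta_0$ such that
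\[
Q\,\xi(\mathbf e(s))\equiv\theta Ds+\theta_0+O(K'/X)\pmod1\qquad(s\in\mathcal S).
\]
Combining this with \eqref{e24}, we obtain integers $n_s$ for which
\[
\beta_s=\frac{c\theta}Q\,s+\frac{c\theta_0+n_s}{DQ}+O(K'/X).
\]
By the pigeonhole principle we fix $n_s$ modulo $DQ$, and we fix the error term to within a small multiple of $1/(KDX)$. This gives a real $\beta$ such that
\[
\Big|\sum_xf(x-cs)\overline{f(x)}\,e\Big(\Big(\frac{c\theta}Q\,s+\beta\Big)x\Big)\Big|\ge\frac X{K'}
\]
for at least $X/K'$ integers $s$.

\bigskip

Finally, put $f_0(x)=f(x)e(-\theta x^2/2Q)$ and $S(t)=\sum_xf_0(x)e(tx)$. Since $c\ne0$, the last inequality and Parseval's identity give
\begin{align*}
\frac{X^3}{K'}&\le\sum_h\Big|\sum_xf_0(x+h)\overline{f_0(x)}\,e(\beta x)\Big|^2\\
&=\int_0^1|S(t)|^2\,|S(t-\beta)|^2\,dt\le X\sup_t|S(t)|^2 .
\end{align*}
Hence $\sup_t|S(t)|\ge X/K'$, which contradicts \eqref{e3}. So \eqref{e14} holds. This establishes (III) and completes the proof of the Theorem.

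\end{document}
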